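\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}

\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cG{{\mathcal G}}\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}\def\cO{{\mathcal O}}\def\cS{{\mathcal S}}\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}\def\cZ{{\mathcal Z}}
\def\gb{{\mathfrak b}}\def\gg{{\mathfrak g}}\def\gh{{\mathfrak h}}\def\gi{{\mathfrak i}}
\def\gl{{\mathfrak l}}\def\gp{{\mathfrak p}}\def\gq{{\mathfrak q}}\def\gs{{\mathfrak s}}
\def\gu{{\mathfrak u}}
\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\ii{{\mathrm i}}
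\def\ra{\rightarrow}\def\bra{\langle}\def\ket{\rangle}
\def\red{/\!\!/\!\!/}\def\git{/\!\!/}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\pagestyle{plain}

\title{Unitarity, finite generation, and the Higgs branch conjecture for gauged vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cV$ be a vertex superalgebra of central charge $c$ with the positivity that comes from four-dimensional unitarity. We prove that if its associated graded algebra has finitely many generators of each $R$-charge, then $\cV$ is strongly generated by finitely many fields of weight at most $\max\{2,(9-c)/8\}$. We then show that a homological form of this hypothesis, and a strong form of the Higgs branch conjecture of Beem and Rastelli, are both preserved by BRST reduction at level $-2h^{\vee}$. As an application, we prove the Higgs branch conjecture for every Lagrangian $N=2$ superconformal theory with connected gauge group $G$ and arbitrary symplectic matter representation $M$: the vertex algebra is strongly finitely generated and quasi-lisse, and its associated variety is the Hamiltonian reduction of $M$ by $G$.
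\end{abstract}

\maketitle

\section{Introduction}

There are two standard ways to remove an affine vertex algebra from a larger vertex algebra $\cA$. One can pass to its commutant, or, when the level is $k=-2h^{\vee}$, one can {\it gauge} it by passing to the relative semi-infinite cohomology $\cA\red G$. In both cases the first question is whether the result is strongly finitely generated. Creutzig and Linshaw \cite{CL} answered this for a large class of commutants at generic level, by degenerating them to orbifolds of free field algebras. Their method does not reach the levels where $k+h^{\vee}$ is a negative rational number, since complete reducibility fails there. The level $-2h^{\vee}$ is one of these.

This level is important because of the correspondence \cite{B-R} between four-dimensional $N=2$ superconformal field theories and vertex algebras. A {\it Lagrangian} theory is given by a connected reductive group $G$, with Lie algebra $\gg$, and a finite-dimensional symplectic representation $M$ such that
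\begin{equation}\label{anomaly}
\tr_M(\xi\xi')=2\tr_{\gg}(\mathrm{ad}\,\xi\ \mathrm{ad}\,\xi'),\qquad \xi,\xi'\in\gg .
\end{equation}
Its vertex algebra is $\cV(G,M)=\cS(M)\red G$, where $\cS(M)$ is the $\beta\gamma$-system on $M$. Beem and Rastelli \cite{BR} conjectured that the associated variety \cite{AI} of the vertex algebra of any $N=2$ superconformal theory is the Higgs branch of that theory. For Lagrangian theories, the prediction is that $\cV(G,M)$ is strongly finitely generated and
\begin{equation}\label{hbc}
X_{\cV(G,M)}\cong M\red G=\mu^{-1}(0)\git G
\end{equation}
as Poisson varieties, where $\mu$ is the moment map. In particular, $\cV(G,M)$ should be quasi-lisse in the sense of \cite{AK}.

Statements of this kind have been proven for particular families. Arakawa \cite{AII} treated the theories of class $\cS$ in genus zero. Arakawa, Dai and Song \cite{ADS} proved \eqref{hbc} for several families with classical gauge groups, including superconformal QCD. He \cite{He} found strong generators for $G=\mathrm{SL}(n)$ and $M=\gg\oplus\gg$. Related chiralizations of Hilbert schemes, hypertoric varieties and quiver varieties appear in \cite{AKM,AFM,CSYZ}, and Riesen \cite{R} proved the analogous statement for orbifolds by finite groups. For general $(G,M)$, the moment map need not be flat, the cohomology need not lie in a single degree, and $M$ need not have an invariant Lagrangian subspace.

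We approach the problem through unitarity. A vertex algebra $\cV$ coming from four dimensions carries an extra grading by $R$-charge and a positive definite inner product. This structure, called graded unitarity, was introduced by Ardehali, Beem, Lemos and Rastelli \cite{ABLR} and developed by Beem and Garner \cite{BG}. We use only part of it, which we call a {\it positive $R$-grading}. It determines a supercommutative differential algebra $\gr(\cV)$. Our main results, for vertex algebras with such a grading, are the following.
\begin{enumerate}
\item If $\gr(\cV)$ has finitely many generators of each $R$-charge, then it has finitely many generators altogether, and their weights are at most
$$\max\Big\{2,\ \frac{9-c}{8}\Big\},$$
where $c$ is the central charge. These fields strongly generate $\cV$ (Corollary \ref{cor:bound}).
\item Say that $\cA$ has {\it finite type} if $\gr(\cA)$ has finitely many generators, relations and higher syzygies of each $R$-charge. If $\cA$ has finite type, so does $\cA\red G$. If $\cA$ also satisfies a strong form of the Higgs branch conjecture, so does $\cA\red G$, and $X_{\cA\red G}\cong X_{\cA}\red G$ (Theorem \ref{main}).
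\item For every $(G,M)$ satisfying \eqref{anomaly}, $\cV(G,M)$ is strongly finitely generated and quasi-lisse, and \eqref{hbc} holds (Corollary \ref{lagrangian}).
\end{enumerate}

The bound in (1) is proven in Section \ref{sect:bound} by evaluating $[L_2,L_{-2}]$ on a generator of maximal weight in its $R$-charge. Positivity of composite operators has been used before to bound central charges \cite{B-R,LRS,ABLR}; here it takes the place of a Noetherian property. The proof of (2) has three ingredients. The first is the Hodge theory and formality of the BRST complex. This is due to Beem and Garner \cite{BG}, following \cite{FGZ,DGMS}, and we rederive it from our axioms in Section \ref{sect:brst}. The second is a factorization property of the homology of $\gg[t]$, which is a form of the level zero case of Teleman's Borel--Weil--Bott theory \cite{T}. In Sections \ref{sect:current} and \ref{sect:type} we use it to control one $R$-charge at a time. The third is a Hilbert--Mumford argument for arcs, given in Section \ref{sect:main}, in which formality substitutes for the missing Reynolds operator.

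In Section \ref{sect:examples} we give some examples, including $C_2$-cofinite ones, and a linear degree bound for the rings $\C[\mu^{-1}(0)]^G$. In Section \ref{sect:coset} we return to the commutants of \cite{CL}, and describe their simple quotients at level $-2h^{\vee}$ under a regularity assumption on $\mu$.

In physical terms, (1) says that under its hypothesis a generator of weight $h>2$ forces the four-dimensional central charge $-c/12$ to exceed $(8h-9)/12$. Statement (2) reduces the Higgs branch conjecture for a gauge theory to properties of its matter sectors. Neither statement requires a Lagrangian. However, we verify their hypotheses only for free fields and their reductions, and we do not prove the conjecture for isolated non-Lagrangian theories.

\section{Vertex algebras}\label{sect:voa}

Throughout, a vertex algebra means a vertex superalgebra $\cV$ over $\C$ with a conformal vector $L$. We assume that the weights lie in $\frac12\Z_{\geq0}$, that the weight spaces $\cV[h]$ are finite-dimensional, and that $\cV[0]=\C1$. We write $a(z)=\sum a(n)z^{-n-1}$, $a\circ_nb=a(n)b$, $L_n=L(n+1)$ and $\partial=L_{-1}$. A set {\it strongly generates} $\cV$ if the normally ordered monomials in its elements and their derivatives span $\cV$.

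Let $C_2(\cV)$ be the span of all $a\circ_{-2}b$. Then $R_{\cV}=\cV/C_2(\cV)$ is a Poisson superalgebra under $\circ_{-1}$ and $\circ_0$, and its reduced spectrum $X_{\cV}$ is the {\it associated variety}. A strongly finitely generated $\cV$ is {\it quasi-lisse} if $X_{\cV}$ has finitely many symplectic leaves. For an affine Poisson variety $Y$ with a Hamiltonian $G$-action, $Y\red G$ denotes $\mu^{-1}(0)\git G$ with its reduced structure.

\subsection{Affine vertex algebras} Unless stated otherwise, $\gg$ is semisimple with Killing form $\kappa$, and $G$ is the corresponding simply connected group. The affine vertex algebra $V^{-1}(\gg,\kappa)$ attached to the form $-\kappa$ has level $-2h^{\vee}$ on each simple ideal. Fix a basis $\{\xi_i\}$ of a compact real form of $\gg$, orthonormal for $-\kappa$. Its structure constants $f_{ijk}$ are real and totally antisymmetric. The corresponding currents are $J^i(z)=\sum J^i_nz^{-n-1}$.

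\subsection{$R$-gradings} Suppose that $\cV=\bigoplus_{m\geq 0}\cV_m$ has a second vector space grading, by integers, which is compatible with weight. We call $m$ the {\it degree}; it is twice the $R$-charge. Suppose also that $\cV$ has a positive definite Hermitian form $\bra\,,\ket$ for which the spaces $\cV_m[h]$ are mutually orthogonal. Let $N$ be the degree operator and let $\ii=\sqrt{-1}$. For an operator $X$ of fixed weight with adjoint $X^{\dagger}$, put
$$X^*=\ii^{N}X^{\dagger}\,\ii^{-N}.$$
The map $X\mapsto X^*$ is antilinear and reverses products. If $X$ has degree $e$, then $X^*=\ii^{-e}X^{\dagger}$ has degree $-e$.

\begin{defn}\label{def:R} These data form a positive $R$-grading if the following hold.
\begin{enumerate}
\item $\cV_0=\C1$ and $L\in\cV_2$. The space $\cV_m[h]$ has parity $2h-m$, and is zero if $m>2h$.
\item If $a\in\cV_m$ and $b\in\cV_{m'}$, then $a\circ_nb\in\bigoplus_{j\geq0}\cV_{m+m'-2j}$. The component with $j=0$ vanishes when $n\geq0$.
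\item $L_n^*=L_{-n}$ for all $n$.
\end{enumerate}
A gauge action of $\gg$ on $\cV$ is a homomorphism $V^{-1}(\gg,\kappa)\ra\cV$ such that $J^i\in\cV_2[1]$ and $(J^i_n)^*=-J^i_{-n}$.
\end{defn}

By (2), the degree defines a good increasing filtration \cite{Li}. Hence $V=\gr(\cV)$ is a {\it $\partial$-ring}, that is, a supercommutative algebra with a derivation $\partial$. We identify $V$ with $\cV$ as a vector space, so that $ab$ is the component of $a\circ_{-1}b$ of degree $m+m'$. Homogeneous generators of $V$ as a $\partial$-ring strongly generate $\cV$. We write $V_+=\bigoplus_{m>0}V_m$.

Let $X$ be $L$ or $J^i$. By (2), $X(n)$ is a sum of operators of even degree at most $2$, and of degree at most $0$ if $n\geq0$. Applying $*$ bounds the degrees from below. Thus each mode has only three components, of degrees $2,0,-2$, which we mark by superscripts $+,0,-$, and
\begin{equation}\label{components}
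L_n^+=L_{-n}^-=0\quad(n\geq-1),\qquad (J^i_n)^+=(J^i_{-n})^-=0\quad(n\geq0).
\end{equation}
For $n\geq0$, the operator $X(-n-1)^+$ is multiplication by $\partial^nX/n!$ in $V$. The identity
$$X(n)(a\circ_{-1}b)=a\circ_{-1}X(n)b+\sum_{j=0}^n\binom nj(X(j)a)\circ_{n-1-j}b$$
shows that $X(n)^0$ is a derivation of $V$. In particular, $\gs\gl_2=\bra L_{-1},L_0,L_1\ket$ acts on $V$ by degree-preserving derivations, with $L_1^{\dagger}=L_{-1}$. A gauge action extends this to an action of $\gs\gl_2\ltimes\gg[t]$, where $\xi_it^n$ acts by $(J^i_n)^0$.

\subsection{Free field algebras}\label{freefields} For a symplectic vector space $(M,\Omega)$, the $\beta\gamma$-system $\cS(M)$ has even generators $x\in M$ of weight $\frac12$, with
$$[x_r,y_s]=\Omega(x,y)\delta_{r+s,0},\qquad r,s\in\Z+\tfrac12 .$$
The symplectic fermion algebra $\cG(n)$ has odd generators $\theta^i,\eta^i$ of weight $1$, for $1\leq i\leq n$, whose nonzero brackets are
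$$[\theta^i_r,\eta^j_s]=r\,\delta_{ij}\delta_{r+s,0},\qquad r,s\in\Z\setminus\{0\}.$$
All brackets are superbrackets. The central charges are $-\frac12\dim M$ and $-2n$. We grade both algebras by the number of creation operators. Then conditions (1) and (2) of Definition \ref{def:R} follow from Wick's theorem.

Suppose that $G$ acts on $(M,\Omega)$. Its compact form lies in a compact symplectic group, so it commutes with an antilinear map $\sigma$ such that $\sigma^2=-1$, $\Omega(\sigma x,\sigma y)=\overline{\Omega(x,y)}$, and $\Omega(x,\sigma x)>0$ for $x\neq0$. For the fermions, put $\sigma\theta^i=\eta^i$ and $\sigma\eta^i=-\theta^i$. In both cases there is a positive definite form with $u_r^{\dagger}=\mathrm{sgn}(r)(\sigma u)_{-r}$ for each generator $u$. Equivalently,
\begin{equation}\label{star}
u_r^*=\ii\,(\sigma u)_{-r}.
\end{equation}
On $\cS(M)$ there are quadratic currents $J^i$ for the form $-\frac12\tr_M$, with $[J^i_n,x_r]=(\xi_ix)_{n+r}$. Apply $*$ to this relation, and to $[L_n,u_r]=((h-1)n-r)u_{n+r}$, where $h$ is the weight of $u$. We find that $(J^i_n)^*+J^i_{-n}$ and $L_n^*-L_{-n}$ commute with all $u_r$. They are therefore scalars, and their vacuum expectation values are zero. So $\cS(M)$ and $\cG(n)$ have positive $R$-gradings, and under \eqref{anomaly} the currents define a gauge action on $\cS(M)$. Tensor products of positive $R$-gradings are again positive $R$-gradings.

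\subsection{The Higgs ring} We say that $V_m[h]$ has {\it spin} $p=h-\frac m2\geq0$, and we write $V^p$ for the part of spin $p$. The product of $V$ is additive in the spin, and $\partial$ raises the spin by one. The even subalgebra $V^0$ is the {\it Higgs ring}. Its reduced spectrum is the {\it Higgs branch} \cite{BR}.

\begin{defn} We say that $\cV$ has the Higgs property if every element of $V$ of positive spin is nilpotent modulo the ideal generated by $\{\partial^jf\,|\ f\in V^0,\ j\geq1\}$.
\end{defn}

This clearly holds for $\cS(M)\otimes\cG(n)$, whose Higgs ring is $\Sym(M)\cong\C[M]$.

\begin{lemma}\label{higgslemma} Suppose that $V$ is finitely generated as a $\partial$-ring and that $\cV$ has the Higgs property. Then projection to spin zero induces a surjective Poisson homomorphism $R_{\cV}\ra V^0$ with nilpotent kernel. Hence $X_{\cV}$ is the Higgs branch.
\end{lemma}

\begin{proof} Let $a,b$ have spins $p,p'$. Every component of $a\circ_nb$ has spin at least $p+p'-n-1$, and at least $p+p'-n$ if $n\geq0$. So $C_2(\cV)\subseteq V^{>0}$, the image $I$ of $V^{>0}$ in $R_{\cV}$ is a Poisson ideal with quotient $V^0$, and $I^r$ lies in the image of $V^{\geq r/2}$.

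The algebra $V/(\partial V)$ has finitely many homogeneous generators, and those of positive spin are nilpotent. Hence there is $p_0$ such that $V^p$ lies in the ideal $(\partial V)$ for all $p\geq p_0$. This gives $V^p\subseteq C_2(\cV)+V^{>p}$ for such $p$. The spin is bounded in each weight, so $V^{\geq p_0}\subseteq C_2(\cV)$, and $I$ is nilpotent.
\end{proof}

\section{A bound on the weights of strong generators}\label{sect:bound}

Let $\cV$ have a positive $R$-grading and central charge $c$, and let $V=\gr(\cV)$. We call a vector space graded by degree and weight {\it thin} if, in each degree, the dimensions of the weight spaces are bounded. An $\gs\gl_2$-module graded by positive weights, with finite-dimensional weight spaces, is a direct sum of modules $\C[\partial]v$ that are free over $\C[\partial]$, with $L_1v=0$. Thus $V_+/V_+^2$ is thin exactly when $V$ has finitely many generators of each degree as a $\partial$-ring.

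\begin{thm}\label{thm:bound} Suppose that $(V_+/V_+^2)_m$ is nonzero and finitely generated over $\C[\partial]$. Let $h$ be the largest weight in a minimal homogeneous generating set. Then either $h=2$, or
\begin{equation}\label{ineq}
4h+\frac c2\ \leq\ \frac{9h}{2h+1}.
\end{equation}
\end{thm}

\begin{proof} Let $D=L_2^0$, and let $\tau=L_{-2}^+$ be multiplication by $L$ in $V$. By \eqref{components} and Definition \ref{def:R}(3),
$$L_2=D-\tau^{\dagger},\qquad L_{-2}=D^{\dagger}+\tau .$$
The degree zero parts of the Virasoro relations give
\begin{equation}\label{vir}
[D,D^{\dagger}]-[\tau^{\dagger},\tau]=4L_0+\frac c2,\qquad [L_1,D^{\dagger}]=3\partial .
\end{equation}

Let $P$ be the orthogonal complement of $(V_+^2)_m$ in $V_m$. The operators $D$ and $L_{\pm1}$ are degree-preserving derivations, so they preserve $V_+^2$. Therefore their adjoints $D^{\dagger}$ and $L_{\mp1}$ preserve $P$. As an $\gs\gl_2$-module, $P\cong(V_+/V_+^2)_m$. By the choice of $h$, there is a unit vector $\varphi\in P[h]$ with $L_1\varphi=0$, and $L_1$ is injective on $P[h+2]$.

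Both $D^{\dagger}\varphi$ and $\partial^2\varphi$ lie in $P[h+2]$, and
$$L_1D^{\dagger}\varphi=3\,\partial\varphi,\qquad L_1\partial^2\varphi=(4h+2)\,\partial\varphi .$$
Hence $D^{\dagger}\varphi=\frac{3}{4h+2}\partial^2\varphi$. Since $\|\partial^2\varphi\|^2=2h(4h+2)$, we obtain
$$\|D^{\dagger}\varphi\|^2=\frac{9h}{2h+1}.$$

Suppose that $h\neq2$. Then $\varphi$ is orthogonal to $\tau 1=L$ and to $\tau V_+\subseteq V_+^2$, so $\tau^{\dagger}\varphi=0$. Evaluating the first relation of \eqref{vir} on $\varphi$ gives
$$4h+\frac c2=\frac{9h}{2h+1}-\|D\varphi\|^2-\|\tau\varphi\|^2,$$
which proves \eqref{ineq}.
\end{proof}

The right side of \eqref{ineq} is less than $\frac92$, so the resulting bound $h<\frac{9-c}{8}$ is independent of $m$. Since the weight spaces are finite-dimensional, we obtain

\begin{cor}\label{cor:bound} If $V_+/V_+^2$ is thin, then $V$ is generated as a $\partial$-ring by finitely many elements of weight at most $\max\{2,\frac{9-c}{8}\}$. These elements strongly generate $\cV$.
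\end{cor}

\begin{remark} Equality holds in \eqref{ineq} for $\cG(1)$, where $h=1$ and $c=-2$. Thinness cannot be omitted. The orbifold $\cS(\C^2)^{\mathrm{Sp}(2)}$ has a positive $R$-grading and $c=-1$, but it has minimal strong generators of weights $2,4,6$; see \cite[Section 4]{CL}.
\end{remark}

\section{BRST reduction}\label{sect:brst}

The results of this section are due to Beem and Garner \cite{BG} in the graded-unitary setting. We include the proofs because we assume less.

Let $\cA$ have a positive $R$-grading and a gauge action of $\gg$, and write $A=\gr(\cA)$. Inside the $bc$-system of $\gg$, the fields $\theta^i=-\partial c^i$ and $\eta^i=b^i$ generate $\cG=\cG(\dim\gg)$. The relative BRST complex \cite{FGZ} is $\cC=(\cG\otimes\cA)^G$, with differential
\begin{equation}\label{Q}
Q=\sum_{n}\frac1n\,\theta^i_nJ^i_{-n}-\frac12\sum_{r+s+n=0}\frac{f_{ijk}}{rs}\,\theta^i_r\theta^j_s\eta^k_n .
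\end{equation}
Here repeated indices are summed, and $r,s,n$ run over the nonzero integers. On $\cC$, the operator $Q$ squares to zero, is a derivation of all products $\circ_n$, and kills $L$. It raises the {\it ghost number}, which is the number of $\theta$'s minus the number of $\eta$'s, by one. The total cohomology
$$\cW=\cA\red G=H(\cC,Q)$$
is a vertex algebra of central charge $c_{\cA}-2\dim\gg$.

The algebra $\cC$ inherits a positive $R$-grading, and we put $C=\gr(\cC)$. By \eqref{components}, $Q$ has components of degrees $1$ and $-1$ only. Let $d$ be the component of degree $1$. It is a derivation of $C$ which commutes with $\partial$ and lowers the spin by $\frac12$. Let $\Lambda$ be the exterior algebra on the $\eta^i_{-n}$ with $n>0$, and regard $-\theta^i_{-n}/n$ as the cochain dual to $\xi_it^n$. Reading off the terms of degree $1$ in \eqref{Q}, we have
\begin{equation}\label{classical}
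C=C^{\bullet}(\gg[t],\gg;\Lambda\otimes A),\qquad d=d_{\mathrm{CE}}+\sum_{n>0}\mu^i_n\frac{\partial}{\partial\eta^i_{-n}},\qquad \mu^i_n=\frac{\partial^{n-1}J^i}{(n-1)!}.
\end{equation}
Here $d_{\mathrm{CE}}$ is the Chevalley--Eilenberg differential, and cochains are finite sums of weight-homogeneous ones.

The group $\mathrm{SL}(2)$ acts on $\cC$ by degree-preserving automorphisms, with each pair $(\theta^i,\eta^i)$ spanning a standard representation. Let $w$ be the element $\theta^i\mapsto\eta^i$, $\eta^i\mapsto-\theta^i$, which is unitary. Put $\bar Q=wQw^{-1}$ and $\bar d=wdw^{-1}$.

\begin{lemma}\label{kahler} On $\cC$ we have $Q=d+\bar d^{\dagger}$ and
$$d^2=\bar d^2=[d,\bar d]=[d,\bar d^{\dagger}]=0,\qquad [d,d^{\dagger}]=[\bar d,\bar d^{\dagger}]=\tfrac12[Q,Q^{\dagger}].$$
\end{lemma}

\begin{proof} Consider the derivation $\eta^i\mapsto\theta^i$, $\theta^i\mapsto 0$. Its commutator with $Q$ is
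$$-\frac12\sum_{r+s+n=0}\frac{f_{ijk}}{rs}\theta^i_r\theta^j_s\theta^k_n .$$
This vanishes, because $f_{ijk}\theta^i_r\theta^j_s\theta^k_n$ is symmetric in $r,s,n$ and $\frac1{rs}+\frac1{sn}+\frac1{nr}=0$. So on each weight space, $Q$ is a highest weight vector of weight one for $\mathrm{SL}(2)$. It follows that $aQ+b\bar Q$ is conjugate to $Q$ whenever $(a,b)\neq(0,0)$, and hence
\begin{equation}\label{squares} Q^2=\bar Q^2=[Q,\bar Q]=0.\end{equation}

The compact form of $G$ acts unitarily on $\cG\otimes\cA$, so adjoints on $\cC$ may be computed there. By \eqref{star}, for distinct $i,j,k$,
$$\Big(\frac1n\theta^i_nJ^i_{-n}\Big)^*=\frac{\ii}{-n}\,\eta^i_{-n}J^i_n,\qquad(\theta^i_r\theta^j_s\eta^k_n)^*=-\ii\,\eta^i_{-r}\eta^j_{-s}\theta^k_{-n}.$$
Thus $Q^*=\ii\bar Q$. If $Q=d+\delta$, then $Q^*=\ii(\delta^{\dagger}-d^{\dagger})$. Therefore $\delta=\bar d^{\dagger}$ and $\bar Q=\bar d-d^{\dagger}$. The identities now follow by separating \eqref{squares} according to degree.
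\end{proof}

Let $\Delta=[d,d^{\dagger}]$, let $\cH=\ker\Delta$, and let $\Pi$ be the orthogonal projection onto $\cH$. It preserves weight, degree and ghost number. By finite-dimensional Hodge theory, $\cH$ represents the cohomology of each of $Q$, $d$ and $\bar d$, and $\Pi$ sends a cocycle to its representative.

\begin{thm}\label{hodge} The identification $\cW=\cH$ gives $\cW$ a positive $R$-grading, and $W=\gr(\cW)$ is the $\partial$-ring $H(C,d)$. Its Higgs ring is the Poisson algebra
\begin{equation}\label{higgsring} W^0=\big(A^0/(J^i)\big)^G.\end{equation}
Moreover, $Z=\ker\bar d$ is a subalgebra of $C$, and there are quasi-isomorphisms of differential algebras
\begin{equation}\label{formal}(C,d)\longleftarrow(Z,d)\longrightarrow(W,0)\end{equation}
which preserve weight, degree and ghost number.
\end{thm}

\begin{proof} The products on $\cH$ are $\Pi(a\circ_nb)$, the conformal vector is $\Pi L$, and its modes are $\Pi L_n\Pi$. Since $\Pi$ preserves degree and $\Pi^*=\Pi$, the conditions of Definition \ref{def:R} are inherited from $\cC$. The product in $W$ is $\Pi(ab)$, which is the product of $H(C,d)$.

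The spin zero part of $C$ is $(A^0)^G$, and $d$ kills it. By \eqref{classical}, the boundaries of spin zero are the invariant elements $d(\eta^ia_i)=J^ia_i$ with $a_i\in A^0$. This gives \eqref{higgsring}. On both sides the bracket is the spin zero part of $\circ_0$.

Finally, $\bar d$ is a derivation, so $Z=\cH\oplus\mathrm{im}\,\bar d$ is a subalgebra and $\mathrm{im}\,\bar d$ is an ideal in it. Both $d$ and $d^{\dagger}$ anticommute with $\bar d$, and $\Delta$ is invertible on $\mathrm{im}\,\bar d$. So $d^{\dagger}\Delta^{-1}$ is a contracting homotopy for $d$ on $\mathrm{im}\,\bar d$. Hence the inclusion $Z\ra C$ and the projection $Z\ra Z/\mathrm{im}\,\bar d\cong W$ are quasi-isomorphisms.
\end{proof}

\section{Homology of current algebras}\label{sect:current}

For a finite-dimensional $\gg$-module $E$ and $z\in\C$, let $E(z)$ be the $\gg[t]$-module obtained by evaluation at $z$. For a $\gg[t]$-module $U$, we abbreviate the relative chain complex by
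$$K(U)=C_{\bullet}(\gg[t],\gg;U)=\Big(\bigwedge\nolimits^{\bullet}(\gg[t]/\gg)\otimes U\Big)_{\gg}.$$
The diagonal embedding of $\gg[t]$ gives a map $K(U\otimes U')\ra K(U)\otimes K(U')$, whose transpose is the cup product.

We need two classical facts. By Garland and Lepowsky \cite{GL}, each irreducible $\gg$-module occurs at most once in the total homology $H_{\bullet}(t\gg[t])$. In particular, $K(\C)$ has homology $\C$. By Kostant \cite{Ko}, if $\gb\supseteq\gh$ are a Borel and a Cartan subalgebra and $X$ is a locally finite $\gg$-module, then $H_{\bullet}(\gb,\gh;X)$ is $X_{\gg}$, placed in degree zero.

\begin{lemma}\label{fg} Let $E_1,\dots,E_n$ be finite-dimensional $\gg$-modules and let $S=\C[z_1,\dots,z_n]$. Let $\xi t^j$ act on $U=E_1\otimes\cdots\otimes E_n\otimes S$ by $\sum_lz_l^j\xi^{(l)}$, where $\xi^{(l)}$ acts on $E_l$. Then $K(U)$ is a complex of free $S$-modules whose total homology is finitely generated. Its fibers $K(E_1(z_1)\otimes\cdots\otimes E_n(z_n))$ have finite-dimensional total homology.
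\end{lemma}

\begin{proof} As an $S$-module, $K(U)=(\bigwedge t\gg[t]\otimes E_1\otimes\cdots\otimes E_n)_{\gg}\otimes S$. It is graded by total degree in $t$ and the $z_l$, with finite-dimensional pieces. Filter it by powers of the ideal $(z_1,\dots,z_n)$. The first page of the spectral sequence is
$$\big(H_{\bullet}(t\gg[t])\otimes E_1\otimes\cdots\otimes E_n\big)_{\gg}\otimes S,$$
which is finitely generated by \cite{GL}. Hence so is the homology. Since $S$ has finite global dimension, $K(U)$ is homotopy equivalent to a bounded complex of finitely generated projective modules. This gives the last statement.
\end{proof}

The proof of the next theorem adapts Demazure's proof of Bott's theorem \cite{D}; compare \cite{T}.

\begin{thm}\label{factorization} Let $U$ and $U'$ be tensor products of finite-dimensional evaluation modules at two disjoint finite sets of points. Then $K(U\otimes U')\ra K(U)\otimes K(U')$ is a quasi-isomorphism.
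\end{thm}

\begin{proof} The diagonal maps are coassociative and cocommutative, so it is enough to split off one point at a time. After translating $t$, we may assume that $U$ is an evaluation module at $0$. Then the action on $U'$ extends to $\gg[t,t^{-1}]$.

Let $\gi=\gb+t\gg[t]$. In this proof, coefficient modules are finite-dimensional and $\gh$-diagonalizable. For an $\gi$-module $E$, write $K'(E)=C_{\bullet}(\gi,\gh;E)$. If $E$ is a $\gg[t]$-module, then $K'(E)\ra K(E)$ is a quasi-isomorphism. This follows from Kostant's theorem and the Hochschild--Serre spectral sequences for the ideal $t\gg[t]$. Let $\cT$ be the class of $\gi$-modules $E$ for which
$$K'(E\otimes U')\ra K'(E)\otimes K'(U')$$
is a quasi-isomorphism. If two terms of a short exact sequence lie in $\cT$, so does the third. Since $U$ is an iterated extension of characters $\C_{\lambda}$ of $\gi$, it suffices to show that $\C_{\lambda}\in\cT$ for all integral weights $\lambda$. We use induction on $|\lambda|$. The case $\lambda=0$ holds because $K'(\C)$ has homology $\C$.

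Let $\lambda\neq0$. There is a root $\alpha$ with $n=-\lambda(\alpha^{\vee})\geq1$, which is either simple or the lowest root of a simple ideal. In the first case put $e=e_{\alpha}$ and $f=e_{-\alpha}$. In the second case put $e=e_{\alpha}t$ and $f=e_{-\alpha}t^{-1}$. Then $\gp=\gi+\C f$ is a minimal parabolic subalgebra of $\gg[t,t^{-1}]$, and
$$\gp=\gl\ltimes\gu,\qquad\gl=\gh+\C e+\C f,\qquad\gi=(\gh+\C e)\ltimes\gu .$$
Put $\chi=\lambda+\frac{n-1}{2}\alpha$, so that $\chi(\alpha^{\vee})=-1$.

We claim that $K'(F\otimes\C_{\chi})$ is acyclic for every $\gp$-module $F$. Indeed, $X=H_q(\gu;F)$ is a locally finite $\gl$-module. The complex $C_{\bullet}(\gh+\C e,\gh;X\otimes\C_{\chi})$ is the map $e:X_{-\chi-\alpha}\ra X_{-\chi}$. This is bijective, since $\alpha^{\vee}$ acts on the two spaces by $-1$ and $1$. The claim follows from the Hochschild--Serre spectral sequence for $\gu$.

Now let $F$ be the $n$-dimensional irreducible $\gl$-module of highest weight $\frac{n-1}{2}\alpha$, with $\gu$ acting trivially. Applying the claim to $F$ and to $F\otimes U'$ shows that $F\otimes\C_{\chi}\in\cT$. The composition factors of this module are $\C_{\lambda+j\alpha}$ for $0\leq j<n$. For $0<j<n$ we have
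$$|\lambda+j\alpha|^2=|\lambda|^2-j(n-j)|\alpha|^2<|\lambda|^2,$$
so these factors lie in $\cT$ by induction. Therefore $\C_{\lambda}\in\cT$.
\end{proof}

\section{Vertex algebras of finite type}\label{sect:type}

In this section, an {\it algebra} is a supercommutative algebra $B=\bigoplus_{\nu\geq0}B_{\nu}$ with an odd differential preserving $\nu$, such that $B_0$ has cohomology $\C$. Let $B_+=\bigoplus_{\nu>0}B_{\nu}$. The {\it Harrison complex} $\gq(B)$ is the quotient of the bar complex $\bigoplus_{r\geq1}B_+^{\otimes r}$ by the shuffle products. We shift parities so that the term $r=1$ is $B_+$, and write $H\gq(B)$ for the homology. We use the following standard properties \cite{Q,LV}.
\begin{enumerate}[(H1)]
\item The $r$-th term is a Schur functor of $B_+$, and $r\leq\nu$. Hence $\gq$ preserves quasi-isomorphisms. For a multiplicative filtration of $B$ by subcomplexes that is finite on each graded piece, $H\gq(B)$ has a filtration whose associated graded space is a subquotient of $H\gq(\gr B)$.
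\item There is a natural quasi-isomorphism $\Sym(\gq(B))\ra B$. The differential on the left is that of $\gq(B)$ plus a quadratic term.
\item $H\gq(B\otimes B')=H\gq(B)\oplus H\gq(B')$.
\item If the differential of $B$ is zero, then $B_+/B_+^2$ is a direct summand of $H\gq(B)$. It is all of $H\gq(B)$ if $B$ is also free.
\end{enumerate}

\begin{defn} A vertex algebra $\cV$ with a positive $R$-grading has finite type if $H\gq(\gr(\cV))$ is thin.
\end{defn}

This condition concerns one degree at a time, and does not presuppose finite generation. By (H4), it implies the hypothesis of Corollary \ref{cor:bound}, and it holds for $\cS(M)\otimes\cG(n)$.

For a finite-dimensional $\gg$-module $E$, let $E[\partial]=\C[\partial]\otimes E$. We let $\xi t^n$ send $\partial^je/j!$ to $\partial^{j-n}(\xi e)/(j-n)!$, or to zero if $j<n$. The graded dual is $E^*\otimes\C[z]$, on which $\xi t^n$ acts by $\xi\otimes z^n$.

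\begin{lemma}\label{freecase} Let $E=\bigoplus_{\nu>0}E_{\nu}$, where each $E_{\nu}$ is a finite-dimensional $\gg$-module graded by parity and by positive weights. Let $B=C^{\bullet}(\gg[t],\gg;\Sym E[\partial])$. Then $H\gq(B)$ is thin with respect to $\nu$.
\end{lemma}

\begin{proof} A given value of $\nu$ involves finitely many summands of $E$, and boundedly many factors. So we may assume that $E$ is finite-dimensional, and consider the part of $\gq(B)$ with exactly $n$ factors from $E[\partial]$. Replace $E$ by $E^{\oplus n}$, and let $\cL$ be the graded dual of the part of the Harrison complex which is linear in each summand. The complex we want is dual to the invariants of the symmetric group in $\cL$. It is therefore enough to bound the dimensions of the weight spaces of $H(\cL)$.

For $I\subseteq\{1,\dots,n\}$, put $K_I=K\big(\bigotimes_{l\in I}E^*\otimes\C[z_l]\big)$. Then $\cL$ is a finite direct sum of shifted copies of the products $K_{I_1}\otimes\cdots\otimes K_{I_r}$, where the nonempty sets $I_j$ partition $\{1,\dots,n\}$. Its differential is built from those of the $K_I$ and from the diagonal maps $K_{I\sqcup I'}\ra K_I\otimes K_{I'}$. All of these are linear over $S=\C[z_1,\dots,z_n]$. Thus $\cL$ is a complex of free $S$-modules, bounded below in homological degree. By Lemma \ref{fg} and the filtration by $r$, the $S$-module $H(\cL)$ is finitely generated.

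Let $z\in\C^n$ be a point whose coordinates are not all equal. Choose a partition $\{1,\dots,n\}=I\sqcup I'$ into nonempty sets with $z_l\neq z_{l'}$ for $l\in I$ and $l'\in I'$. For any subset $J$, consider the algebra
$$B_J=C^{\bullet}\Big(\gg[t],\gg;\ \Sym\bigoplus_{l\in J}E(z_l)\Big),$$
where arbitrary cochains are allowed in each multidegree. Its cohomology is finite-dimensional in each multidegree by Lemma \ref{fg}. Hence the dual of the fiber $\cL_z$ is quasi-isomorphic to the part of $\gq(B_{I\sqcup I'})$ of multidegree $(1,\dots,1)$. By Theorem \ref{factorization}, the cup product $B_I\otimes B_{I'}\ra B_{I\sqcup I'}$ is a quasi-isomorphism. By (H1) and (H3),
$$H\gq(B_{I\sqcup I'})=H\gq(B_I)\oplus H\gq(B_{I'}),$$
which has no component of multidegree $(1,\dots,1)$. So $\cL_z$ is acyclic.

It follows that $H(\cL)$ vanishes after localization at $z$. Otherwise its lowest nonzero localized homology module would have a nonzero fiber, by Nakayama's lemma, and this fiber would be a homology group of $\cL_z$. Thus $H(\cL)$ is a finitely generated graded $S$-module supported on the line $z_1=\cdots=z_n$. Its Hilbert function is therefore bounded.
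\end{proof}

\begin{thm}\label{finitetype} If $\cA$ has finite type and a gauge action of $\gg$, then $\cW=\cA\red G$ has finite type.
\end{thm}

\begin{proof} Grade $C$ by $\nu=(\text{degree})-(\text{ghost number})$. Then $\theta^i$ has $\nu=0$, $\eta^i$ has $\nu=2$, and $\nu$ is the degree on $A$. The differential $d$ preserves $\nu$, and the part with $\nu=0$ has cohomology $H^{\bullet}(\gg[t],\gg)=\C$. So $W_+$ is the same for the two gradings. Since $\nu$ is at most twice the degree, it suffices to show that $H\gq(W)$ is thin with respect to $\nu$. By \eqref{formal}, $H\gq(W)\cong H\gq(C)$. We now use (H1) repeatedly to simplify $C$.

Filtering by the number of $\eta$'s removes the second term of $d$ in \eqref{classical}. Next, let $U=\gq(A)$. The map $\Sym(U)\ra A$ of (H2) is $\gg[t]$-equivariant by naturality, so we may replace $A$ by $\Sym(U)$. Filtering by polynomial degree in $U$ removes the quadratic term of its differential. We are left with
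$$C^{\bullet}(\gg[t],\gg;\Lambda\otimes\Sym U),$$
where $U$ is a complex of $\gs\gl_2\ltimes\gg[t]$-modules.

Each $U_{\nu}$ is a bounded complex. By truncation it has a finite filtration by subcomplexes, each of whose quotients is acyclic or is one of the homology modules. Let $X$ be such a homology module. Its weights are positive, and it is thin by hypothesis, so it is free of finite rank over $\C[\partial]$. Its lowest weight space $E$ is killed by $L_1$ and $t\gg[t]$, so $E[\partial]$ is a submodule, and the quotient has smaller rank. By induction, $X$ has a finite filtration with quotients of the form $E[\partial]$.

These filtrations induce a multiplicative filtration on $\Sym U$. We pass to the associated graded algebra and discard the acyclic summands of $\gr U$. Since $\Lambda$ is the symmetric algebra on an odd copy of $\gg[\partial]$, the result is an algebra as in Lemma \ref{freecase}. All the complexes used here have finite-dimensional weight spaces, so (H1) applies at each step.
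\end{proof}

\section{Gauging larger structures: the associated variety}\label{sect:main}

In this section $\cA$ has finite type, the Higgs property, and a gauge action of $\gg$. By Corollary \ref{cor:bound}, $A$ is a finitely generated $\partial$-ring. So the Higgs branch $Y$ of $\cA$ is an affine Poisson variety, and the $J^i$ define a moment map for the action of $G$ on it.

Put $\cO=\C[[t]]$ and $F=\C((t))$. A {\it point} of $A$ is a homomorphism $\chi:A\ra\C$. It is equivalent to the homomorphism of $\partial$-rings $\gamma:A\ra\cO$ given by $\gamma(a)=\chi(e^{t\partial}a)$. Restricting $\gamma$ to $A^0$ gives an arc $x\in Y(\cO)$. The action of $\gg[t]$ on $A$ integrates to $G(\cO)$. Since $t\gg[t]$ lowers the spin, it kills $A^0$, so $G(\cO)$ acts on the arc $x$ in the usual way. Let $\cZ$ be the set of points which kill all $\mu^i_n$. It is stable under $G(\cO)$.

We use Kempf's rational form of the Hilbert--Mumford criterion \cite[Section 4]{Ke}. Let a connected reductive group act on an affine variety over a perfect field. If the geometric orbit closure of a rational point $x$ meets a closed invariant subvariety $O$ defined over that field, then there is a cocharacter $\lambda$ defined over that field with $\lim_{s\ra0}\lambda(s)x\in O$.

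\begin{lemma}\label{arcs} Let $\Phi\in A^G$ have positive spin, and suppose that its restriction to $\cZ$ is $G(\cO)$-invariant. Then $\Phi$ vanishes at every point of $\cZ$ whose arc has constant image in $Y\git G$.
\end{lemma}

\begin{proof} Let $\gamma$ be such a point, with arc $x$. Let $O\subseteq Y$ be the closed orbit over the image of $x$. Viewed as an $F$-point, $x$ has an orbit closure which meets $O$. Kempf's theorem gives a cocharacter over $F$ which takes $x$ into $O$ in the limit. It has the form $g\lambda g^{-1}$, with $g\in G(F)$ and $\lambda$ defined over $\C$.

Let $P_{\lambda}$ be the parabolic subgroup of those $q$ for which $\lim_{s\ra0}\lambda(s)q\lambda(s)^{-1}$ exists. By the Iwasawa decomposition, $g=g_1q$ with $g_1\in G(\cO)$ and $q\in P_{\lambda}(F)$. Replacing $\gamma$ by $g_1^{-1}\gamma$, we may assume that
$$x_0=\lim_{s\ra0}\lambda(s)x$$
exists and lies in $O(F)$.

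Grade $A$ by the $\lambda$-weight $\omega$, with the sign convention $f(\lambda(s)y)=s^{\omega(f)}f(y)$. Since the limit exists, $\gamma$ kills the elements of $A^0$ with $\omega<0$. We claim that it kills all elements of $A$ with $\omega<0$.

Choose finitely many generators $a_l$ of the $\partial$-ring $A$, homogeneous for $\omega$ and for the spin $p$. If the claim fails, there is an $l$ with $\gamma(a_l)\neq0$ and $\omega(a_l)<0$. Every such $a_l$ has positive spin. Let $\rho>0$ be the maximum of $-\omega(a_l)/p(a_l)$ over these $l$, and grade $A$ by $e=\omega+\rho p$. Then $\partial$ raises $e$ by $\rho$, and every generator not killed by $\gamma$ has $e\geq0$. So $\gamma$ kills all elements with $e<0$. Consequently the projection to $e=0$, followed by $\gamma$, is a ring homomorphism $A\ra\cO$ which kills $\partial A$. It does not kill a generator attaining the maximum. That generator has positive spin and is not nilpotent modulo $(\partial A)$, contrary to the Higgs property. This proves the claim.

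By the claim, the projection to $\omega=0$ followed by $\gamma$ is a homomorphism of $\partial$-rings $\gamma_0:A\ra\cO$. It lies in $\cZ$, and it agrees with $\gamma$ on $\Phi$. Its arc is $x_0$, which lies in $O(\cO)$ because $O$ is closed. The orbit map $G\ra O$ is smooth, so by Hensel's lemma some element of $G(\cO)$ carries $x_0$ to a constant arc. By the Higgs property, $\Phi$ vanishes at every point whose arc is constant. Hence $\Phi$ vanishes at $\gamma_0$, and so at $\gamma$.
\end{proof}

\begin{lemma}\label{higgsdescends} The reduction $\cW=\cA\red G$ has the Higgs property.
\end{lemma}

\begin{proof} Let $v\in\cH$ be homogeneous of positive spin. Odd elements square to zero, so assume that $v$ is even. Let $\Phi\in A^G$ be the component of $v$ containing no $\theta$ or $\eta$. The component of $dv=0$ with one $\theta$ and no $\eta$ shows that $t\gg[t]\cdot\Phi$ lies in the ideal generated by the $\mu^i_n$. Since $G(\cO)=G\ltimes\exp(t\gg[[t]])$, the restriction of $\Phi$ to $\cZ$ is $G(\cO)$-invariant.

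The algebra $A$ has countable dimension over $\C$, so the Nullstellensatz holds for it. By Lemma \ref{arcs}, for some $e\geq1$ there is a finite expression
$$\Phi^e=\sum_{i,n}\mu^i_n\,a_{i,n}+\sum_{l=1}^rf_l\,a_l,\qquad a_{i,n},\,a_l\in A,$$
in which each $f_l$ has the form $\partial^jf$ with $f\in(A^0)^G$ and $j\geq1$. Both $d$ and $\bar d$ lower the spin and commute with $\partial$, so they kill the $f_l$.

For each algebra $B$ in \eqref{formal}, let $B[\epsilon]$ be the Koszul complex obtained by adjoining odd variables $\epsilon_1,\dots,\epsilon_r$ with $d\epsilon_l=f_l$. Let $y\in C[\epsilon]$ be the $G$-average of
$$\sum\eta^i_{-n}a_{i,n}+\sum\epsilon_la_l .$$
By \eqref{classical}, each term of the cocycle $v^e-dy$ contains some $\theta$, $\eta$ or $\epsilon$. It thus lies in an ideal generated by finitely many odd elements, and is nilpotent. Hence the class of $v$ in $H(C[\epsilon])$ is nilpotent.

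The complex $B[\epsilon]$ is an iterated mapping cone, so \eqref{formal} induces an isomorphism of algebras $H(C[\epsilon])\cong H(W[\epsilon])$. It matches the classes of $v$, since $v\in Z$. The differential of $W$ is zero, so $H(W[\epsilon])$ is graded by the number of $\epsilon$'s, and its degree zero part is $W/(f_1,\dots,f_r)$. Therefore $v$ is nilpotent in this quotient. The classes of the $f_l$ are derivatives of elements of $W^0$, which completes the proof.
\end{proof}

The next lemma is the argument of Sjamaar and Lerman \cite{SL}, applied to each leaf.

\begin{lemma}\label{leaves} If $Y$ has finitely many symplectic leaves, so does $Y\red G$.
\end{lemma}

\begin{proof} The leaves of $Y$ are smooth locally closed subvarieties \cite{BrG}, and they are $G$-stable. Represent a point of $Y\red G$ by $y\in\mu^{-1}(0)$ with closed orbit. Let $H$ be its stabilizer, which is reductive, let $\Sigma$ be its leaf, and let $T=T_y\Sigma$. Then $\gg y\subseteq T$ is isotropic. Put $r(y)=\dim((\gg y)^{\perp}/\gg y)^H$.

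Let $I$ be the ideal of $Gy$. By reductivity, the map $I^G\ra(I/I^2)^G\ra((T/\gg y)^*)^H$ is surjective. So the Hamiltonian vectors of invariant functions at $y$ fill $((\gg y)^{\perp})^H$, and the Poisson tensor of $Y\red G$ has rank $r(y)$ at the image of $y$.

Consider the points of $\Sigma\cap\mu^{-1}(0)$ with stabilizer $H$. The tangent space to this set at any point $y'$ lies in $((\gg y')^{\perp})^H$. The quotient map is constant on the orbits of the normalizer of $H$, which have dimension $\dim(\gg y')^H$. So the subset where $r(y')=r$ has image of dimension at most $r$. There are finitely many $\Sigma$, and finitely many $H$ up to conjugacy \cite{Lu}. Hence the locus of rank $r$ in $Y\red G$ has dimension at most $r$. It is a union of leaves of dimension $r$, so it contains only finitely many.
\end{proof}

We can now state our main result.

\begin{thm}\label{main} Let $\cA$ be a vertex algebra with a positive $R$-grading, of finite type, with a gauge action of a semisimple Lie algebra $\gg$. Let $\cW=\cA\red G$ and $c=c_{\cA}-2\dim\gg$.
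\begin{enumerate}
\item $\cW$ has a positive $R$-grading and finite type. The $\partial$-ring $\gr(\cW)$ is generated by finitely many elements of weight at most $\max\{2,\frac{9-c}{8}\}$, and these strongly generate $\cW$.
\item If $\cA$ has the Higgs property, so does $\cW$. In this case $X_{\cW}$ is the Higgs branch of $\cW$, and $X_{\cW}\cong X_{\cA}\red G$ as Poisson varieties.
\item If $\cA$ has the Higgs property and is quasi-lisse, then $\cW$ is quasi-lisse.
\end{enumerate}
\end{thm}

\begin{proof} Part (1) follows from Theorems \ref{hodge} and \ref{finitetype} and Corollary \ref{cor:bound}. Part (2) follows from Lemma \ref{higgsdescends} and \eqref{higgsring}, together with Lemma \ref{higgslemma} for $\cA$ and $\cW$. Part (3) then follows from Lemma \ref{leaves}.
\end{proof}

\begin{cor}\label{lagrangian} Let $G$ be a connected reductive group, and let $M$ be a symplectic representation satisfying \eqref{anomaly}. Then $\cV(G,M)$ is strongly generated by finitely many fields of weight at most
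$$\max\Big\{2,\ \frac{18+\dim M+4\dim\gg}{16}\Big\},$$
which also generate $\gr(\cV(G,M))$ as a $\partial$-ring. There is a surjective graded Poisson homomorphism
$$R_{\cV(G,M)}\ra\C[\mu^{-1}(0)]^G$$
with nilpotent kernel. In particular, $X_{\cV(G,M)}\cong M\red G$, the algebra $\cV(G,M)$ is quasi-lisse, and its conformal vector is nilpotent in $R_{\cV(G,M)}$.
\end{cor}

\begin{proof} Let $\xi$ be a central element of the Lie algebra of a maximal compact subgroup. It acts on $M$ by a skew-Hermitian operator, and $\tr_M(\xi^2)=0$ by \eqref{anomaly}. So the center of $\gg$ acts trivially. If it has dimension $n$, then $\cV(G,M)$ is the reduction of $\cA=\cS(M)\otimes\cG(n)$ by $[\gg,\gg]$. We have seen that $\cA$ satisfies all the hypotheses of Theorem \ref{main}, with $X_{\cA}=M$. Here $c=-\frac12\dim M-2\dim\gg$. The homomorphism is that of Lemma \ref{higgslemma}, and it kills $L$ because $L$ has spin one.
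\end{proof}

\section{Some examples}\label{sect:examples}

By \cite{BG}, the vertex algebras $\cV(G,M)$ are simple. Corollary \ref{lagrangian} therefore produces a simple quasi-lisse vertex algebra from every solution of \eqref{anomaly}.

\begin{example} Take a bipartite graph, with orthogonal spaces $\C^{n_v}$ at the vertices of one color and symplectic spaces $\C^{n_v}$ at those of the other. Let $M$ be the sum of $\C^{n_u}\otimes\C^{n_v}$ over the edges. Let $G$ be the product of the special orthogonal and symplectic groups at a chosen set of vertices. Then \eqref{anomaly} holds if, at each chosen vertex $v$,
$$\sum_{u\sim v}n_u=2n_v-4\quad(v\text{ orthogonal}),\qquad\sum_{u\sim v}n_u=2n_v+4\quad(v\text{ symplectic}).$$
So the Higgs branch conjecture holds for all such orthosymplectic quivers, whether or not $M$ has an invariant Lagrangian subspace.
\end{example}

\begin{example} By Corollary \ref{lagrangian}, $\cV(G,M)$ is $C_2$-cofinite if and only if $M\red G$ is a point. Lagrangian theories with trivial Higgs branch were studied by Chen, Deb and Rastelli \cite{CDR} as a source of strongly finite vertex algebras. We conclude that the vertex algebra of every such theory with connected gauge group is $C_2$-cofinite.
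\end{example}

\begin{example} The generators of spin zero generate the Higgs ring, and an invariant polynomial of degree $m$ has weight $\frac m2$. Hence, under \eqref{anomaly}, the ring $\C[\mu^{-1}(0)]^G$ of the scheme-theoretic fiber is generated in degree at most
$$\max\Big\{4,\ \frac{18+\dim M+4\dim\gg}{8}\Big\}.$$
This is a statement of classical invariant theory, and the bound is linear in the dimensions.
\end{example}

\section{Simple quotients of cosets at negative level}\label{sect:coset}

Let $\cA$ have a positive $R$-grading and a gauge action of $\gg$. An element of $\cA$ killed by all $J^i_n$ with $n\geq0$ is a $Q$-cocycle. So there is a homomorphism
$$\pi:\Com(V^{-1}(\gg,\kappa),\cA)\ra\cA\red G .$$
The following criterion for surjectivity is a variant of Voronov's vanishing theorem \cite{V}; see also \cite{AII,ADS}.

\begin{thm}\label{surj} If the $\mu^i_n$ form a regular sequence in $A$, then $\cA\red G$ lies in ghost number zero and $\pi$ is surjective.
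\end{thm}

\begin{proof} By \eqref{Q}, we have $Q=Q'+Q''$, where $Q'$ lowers the number of $\eta$'s by one, $Q''$ raises the number of $\theta$'s by one, and each preserves the other number. The component of $Q'$ of degree $1$ is the Koszul differential in \eqref{classical}. By hypothesis, $Q'$ is therefore exact wherever the number of $\eta$'s is positive. The spectral sequence of this double complex shows that there is no cohomology in negative ghost number. It also shows that a cocycle $v$ of ghost number zero is exact if its ghost-free component $v_0$ lies in $(\sum_{n>0}J^i_{-n}\cA)^G$. The automorphism $w$ preserves $\cH$ and reverses ghost number, so $\cH$ lies in ghost number zero.

The sesquilinear form $(u,v)=\bra u,\ii^{-N}v\ket$ is nondegenerate on each weight space of $\cA$ and of $\cH$, and it satisfies $(Xu,v)=(u,X^*v)$. Suppose that $v\in\cH$ is orthogonal to the image of $\pi$ under this form. For every $a$ in the commutant, $(a,v_0)=(\Pi a,v)=0$. Hence $v_0\in\sum_{n\geq0}J^i_{-n}\cA$. Averaging over $G$ removes the terms with $n=0$. So $v$ is exact, and $v=0$.
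\end{proof}

\begin{cor} Let $G$ be connected and semisimple, and let $M$ satisfy \eqref{anomaly}. Suppose that the scheme $\mu^{-1}(0)$ has dimension $\dim M-\dim\gg$ and rational singularities. Then the simple quotient of $\Com(V^{-1}(\gg,\kappa),\cS(M))$ is $\cV(G,M)$. It is strongly finitely generated and quasi-lisse, with associated variety $M\red G$.
\end{cor}

\begin{proof} By Musta\c{t}\u{a}'s theorem \cite{Mu}, all jet schemes of the complete intersection $\mu^{-1}(0)$ are irreducible, and so have the expected dimension. Hence the $\mu^i_n$ form a regular sequence. The claim now follows from Theorem \ref{surj}, the simplicity of $\cV(G,M)$, and Corollary \ref{lagrangian}.
\end{proof}

\end{document}
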